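\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{hypothesis}{Hypothesis}
\renewcommand{\thehypothesis}{\Alph{hypothesis}}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\WW}{\mathbf{W}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\nY}[1]{\left\|#1\right\|_Y}
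\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\hash}{hash}
\DeclareMathOperator*{\avg}{avg}

\title{A Tight Iteration Lower Bound for Interior Point Methods\\ by Fingerprinting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $\widetilde{O}(\sqrt{N})$ iteration bound of interior point methods is optimal for semidefinite programs of dimension $N$, up to a factor $N^{o(1)}$, unless every sequential computation with small memory (repeated squaring, for example) can be sped up polynomially in parallel. The lower bound holds for $0,\pm1$ data and inverse polynomial accuracy. It applies to every algorithm whose iterations consist of linear algebra, whatever barrier, weights or perturbations it uses. Under a stronger hypothesis, which models hash chains, we also prove that $N^{1/3-o(1)}$ iterations are necessary for linear programs, and even for two-commodity minimum cost flow with unit capacities.

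The main step is to simulate $T$ steps of a computation by a semidefinite program of dimension close to $T^2$ in which errors grow by only a constant factor in total. The program stores a fingerprint of the memory, and it reads a bit through a small convex certificate that a wrong value would change almost all of the fingerprint.
\end{abstract}

\tableofcontents

\section{Introduction}

Interior point methods are behind much of the recent progress on exact flow algorithms. Their running time is a product of two factors. The first is the number of iterations, which is about $\sqrt{N}$ for a program with $N$ inequalities. The second is the cost of the linear system solved in each iteration. M\k{a}dry~\cite{Mad13} reduced the first factor for flows, but only when capacities are small. To handle large capacities, Gao, Liu and Peng~\cite{GLP21} and then Axiotis, M\k{a}dry and Vladu~\cite{AMV21} accepted the square root and reduced the second factor. Cheap iterations have since led to almost-linear time for minimum cost flow~\cite{CKL22}.

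This development went around the question that started it. Can a better method solve general instances with polynomially fewer than $\sqrt N$ linear system solves? No such method is known for linear or semidefinite programming, and the known lower bounds concern particular families of methods or black-box models.

In this paper we answer the question for semidefinite programming: under a standard assumption, no such method exists. We also show that the number of solves for linear programming cannot drop below $N^{1/3-o(1)}$.

\subsection{Previous work}

Renegar~\cite{Ren88} proved that $O(\sqrt N\log(1/\eps))$ Newton steps solve a linear program to accuracy $\eps$. Nesterov and Nemirovski~\cite{NN94} extended the bound to every self-concordant barrier of parameter $N$, and in particular to semidefinite programs of dimension $N$. Lee and Sidford~\cite{LS14} replaced $N$ by the rank for linear programs. The exponent $1/2$ has been lowered only under structural assumptions. It is $1/3$ for unit-capacity flows, using $\ell_p$-regularized steps~\cite{KLS20,AMV20}, and for problems defined by M-matrices~\cite{Vla25}. The almost-linear time flow algorithms, including the recent simplification~\cite{KMPS26}, take more iterations rather than fewer.

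On the negative side, there are lower bounds for short-step methods~\cite{NT02}, for methods that stay near the central path of the logarithmic barrier~\cite{DNT08}, and for path following on instances with huge coefficients~\cite{ABGJ18,AGV22}. They do not cover an algorithm that re-weights or perturbs a well-scaled instance as it runs, which is how~\cite{Mad13} obtains its improvement. Lower bounds for parallel convex optimization~\cite{Nem94,BJLLS19} reach about the square root of the dimension, but they hide the objective behind an oracle and do not apply to explicit programs.

Linear programming is P-complete~\cite{DLR79}. However, the usual reduction needs a number of bits of accuracy proportional to the depth of the circuit, so it is consistent with a method that takes $\mathrm{polylog}(N/\eps)$ iterations. The work closest to ours is on refereed games~\cite{FKS95,FK97} and no-signaling proofs~\cite{KRR14}. It yields linear programs that simulate sequential computation at low accuracy, using low-degree extensions in~\cite{FK97,KRR14}. These programs are far too large to say anything about the exponent $1/2$. Feder, Megiddo and Plotkin~\cite{FMP00} solved stable matching in square-root depth by an interior point method, but that problem is not known to be P-complete. Reductions that preserve the exponent of parallel time were studied by Condon~\cite{Con94}.

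\subsection{Our result}

We prove lower bounds on the \emph{depth} (parallel time) of algorithms with polynomial work. Linear systems can be solved in polylogarithmic depth, so these are also lower bounds on iterations.

An instance of \textsc{GapSDP} of size $N$ is a list of at most $N^5$ equations in a symmetric $N\times N$ matrix $X$. Each equation states that a signed sum of entries of $X$ equals $0$, $1$ or $-1$. We must distinguish two cases.
\begin{itemize}
\item \emph{Yes:} some $X\succeq 0$ with entries in $\{0,\pm1\}$ satisfies all equations.
\item \emph{No:} every $X\succeq 0$ violates some equation by more than $N^{-4}$.
\end{itemize}
\textsc{GapLP} is the same problem for a nonnegative vector with $N$ entries. Both are solved by $O(\sqrt N\log N)$ Newton steps (Fact~\ref{fact:ipm}).

A superpolylogarithmic depth lower bound for these problems would separate P from NC, so we need an assumption. A \emph{program} has $w$ one-bit registers with given initial values and a list of $T$ instructions of the form $x_k\leftarrow\neg(x_i\wedge x_j)$. Its output is the final value of $x_1$.

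\begin{hypothesis}\label{hyp:A}
For all $\gamma,\delta>0$, programs with $w\le T^{\gamma}$ cannot be evaluated in depth $O(T^{1-\delta})$ and polynomial work.
\end{hypothesis}

\begin{hypothesis}\label{hyp:B}
There is $a<2$ such that, for all $\delta>0$, programs with $w\le\log^a T$ cannot be evaluated in depth $O(T^{1-\delta})$ and polynomial work.
\end{hypothesis}

Both are worst-case statements. Hypothesis~\ref{hyp:A} follows from the sequentiality of repeated squaring~\cite{RSW96}, and from the existence of the iterated sequential functions used to build verifiable delay functions~\cite{BBBF18}. Hypothesis~\ref{hyp:B} is stronger. It follows if hash chains are sequential against adversaries with subexponential work, as they are for an ideal hash function~\cite{CP18}. Section~\ref{sec:programs} gives the details. Our main theorem is an unconditional reduction.

\begin{theorem}\label{thm:sdp}
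For every $\eta>0$ there is a constant $c$ with the following property. A program with $T$ instructions and $w$ registers can be transformed, deterministically in polylogarithmic depth and polynomial work, into an instance of \textsc{GapSDP} of size
\[ N\le c\,w^{c}\,T^{2+\eta}. \]
It is a yes-instance if the program outputs $1$, and a no-instance otherwise. Hence, under Hypothesis~\ref{hyp:A}, for every $\delta>0$, \textsc{GapSDP} cannot be solved in depth $O(N^{1/2-\delta})$ and polynomial work.
\end{theorem}

\begin{theorem}\label{thm:lp}
Fix $a<2$. A program with $w\le \log^a T$ can be transformed in the same sense into an instance of \textsc{GapLP} with $T^{3+o(1)}$ variables and nonzero coefficients. Hence, under Hypothesis~\ref{hyp:B}, for every $\delta>0$, \textsc{GapLP} cannot be solved in depth $O(N^{1/3-\delta})$ and polynomial work.
\end{theorem}

Call an \emph{iteration} any step that solves polynomially many rational linear systems or least squares problems, and performs any other computation of depth $N^{o(1)}$ and polynomial work, on numbers with polynomially many bits.

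\begin{corollary}\label{cor:iter}
Let $\delta>0$. Under Hypothesis~\ref{hyp:A}, no algorithm solves \textsc{GapSDP} in $O(N^{1/2-\delta})$ iterations. Under Hypothesis~\ref{hyp:B}, no algorithm solves \textsc{GapLP} in $O(N^{1/3-\delta})$ iterations.
\end{corollary}

The second bound already holds for flows with two commodities. In the next statement each edge has capacity $1$ shared by the commodities, has cost $0$ or $-1$, and may be closed to one of the commodities.

\begin{corollary}\label{cor:flow}
Under Hypothesis~\ref{hyp:B}, for every $\delta>0$, the optimal cost of a two-commodity flow in a directed graph with $m$ edges cannot be computed to additive error $m^{-5}$ in depth $O(m^{1/3-\delta})$ and polynomial work, nor in $O(m^{1/3-\delta})$ iterations.
\end{corollary}

We point out what we do not prove. For linear programs a gap between $1/3$ and $1/2$ remains. We give no faster algorithm for single-commodity minimum cost flow, and our method gives no lower bound for it, because with polynomially bounded data that problem has randomized polylogarithmic depth~\cite{KUW86}.

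\subsection{High level overview of our approach}

The usual way to encode a circuit is to constrain each gate to the convex hull of its truth table. If both inputs of a gate are wrong by $p$, its output may then be wrong by $2p$, and after $T$ gates an initial error has grown exponentially. We need an encoding in which one instruction increases the error by a factor of only $1+O(1/T)$.

\paragraph{Fingerprints.}
Think of a fractional solution as a mixture of memory states. The total mass on wrong states does not grow when an instruction is applied. Tracking this mass exactly would take $2^w$ variables. Instead we store a short \emph{fingerprint} $\rho(x)$ of the state $x$, such that different states have overlap at most $\eps=1/T$. One linear test then measures the wrong mass up to a factor $1-\eps$, whether a wrong state differs from the true one in one bit or in all of them.

To execute an instruction we split the fingerprint into at most eight parts, one for each value of the registers involved, as in disjunctive programming~\cite{Bal79}. We update each part by a fixed signed permutation and add the parts together again.

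\paragraph{Reading a register.}
The difficulty is to force the part labeled ``$x_k=b$'' to deserve its label. The exact convex hull of the fingerprints with $x_k=b$ is too complicated to write down. We need a small relaxation of it, all of whose points have overlap at most $\eps$ with every fingerprint that has $x_k\neq b$. We call such a relaxation a \emph{reader}. Its size must be close to $1/\eps$ for the lower bound to be tight.

\paragraph{From $T^3$ to $T^2$.}
A classical fingerprint is a table with about $1/\eps$ hash functions and $1/\eps$ hash values. This gives $T^2$ variables per instruction and $T^3$ in total. A semidefinite program can instead store the matrix $uu^\top$ for a codeword $u\in\{\pm1\}^B$. Overlaps are now squared inner products, so $B\approx1/\eps$ suffices, as in quantum fingerprinting~\cite{BCWW01}. The matrix still has $T^2$ entries, but it adds only $B$ to the barrier parameter.

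To use this we need a code of nearly optimal length whose distance is certified by a semidefinite program barely larger than the code. We use a simplified version of Ta-Shma's walk construction~\cite{TS17}. Sum-of-squares proofs for such codes were developed for decoding~\cite{JQST20}. A single sum-of-squares relaxation for the whole walk would be too large here, since the walk has superconstant length. We cut the walk into blocks of constant length and give each block its own relaxation. Consecutive relaxations share only the second moments of the codeword built so far, and we exhibit a linear function of these moments that contracts in every block.

\section{Preliminaries}

\subsection{General}
Logarithms are in base $2$, $\langle A,B\rangle=\tr(A^\top B)$, and $\avg$ denotes a uniform average. Memory states are vectors in $\F_2^w$, and $e_k$ is the $k$-th unit vector. For $a\in\F_2^w$ we write $\chi_a(x)=(-1)^{a\cdot x}$. All finite fields have characteristic $2$, and $\Tr$ is the trace to $\F_2$. It satisfies $\avg_{\xi}(-1)^{\Tr(\xi y)}=\mathbf 1[y=0]$.

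Our reductions are deterministic, so the hypotheses and the conclusions may both be read for deterministic or for randomized algorithms. By adding dummy instructions and registers we assume that $2\le w\le T$ and that $T$ is large. We write $\ell=\log T$.

\subsection{Programs}\label{sec:programs}
Squaring modulo a $\kappa$-bit number takes $O(\kappa)$ registers and $O(\kappa^2)$ instructions. Suppose that Hypothesis~\ref{hyp:A} fails for some $\gamma,\delta$, and let $t=\kappa^K$ for a large constant $K$. Evaluating all output bits in parallel then performs $t$ successive squarings in depth $t^{1-\delta/2}$ and polynomial work. This would break the time-lock puzzles of~\cite{RSW96}. The same argument applies to any iterated function computed by a polynomial-size circuit.

For Hypothesis~\ref{hyp:B}, take a $\kappa$-bit hash function computed with $O(\kappa)$ registers and $\kappa^{O(1)}$ instructions, and iterate it $2^{\kappa^{0.6}}$ times. Then $w\le\log^{1.7}T$, and polynomial work in $T$ is $2^{o(\kappa)}$.

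\subsection{Systems}
A \emph{system} has several symmetric matrix variables, called \emph{blocks}, and equations of the form used in \textsc{GapSDP}. Its \emph{size} is the sum of the dimensions of the blocks. A \emph{$\tau$-solution} makes every block positive semidefinite and satisfies every equation up to additive error $\tau$. Placing the blocks on the diagonal of one matrix turns a system into an instance of \textsc{GapSDP}. A system is \emph{linear} if all blocks are $1\times1$. In that case we view a list of variables as a diagonal matrix.

\begin{fact}[\cite{NN94}]\label{fact:ipm}
\textsc{GapSDP} and \textsc{GapLP} can be solved by $O(\sqrt N\log N)$ Newton steps.
\end{fact}
Indeed, write the equations as $A(X)=b$, and minimize $z$ subject to $X\succeq0$, $\tr X\le 2N$ and $\|A(X)-b\|_2\le z\le N^{O(1)}$. The standard barrier has parameter $N+O(1)$. The feasible region has polynomial diameter and contains an explicit ball of inverse polynomial radius. The optimum is either $0$ or more than $N^{-4}$.

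\subsection{Polynomials and small-bias sets}
Let $H$ be a subset of size $h$ of a field $\F$. Every function $H^d\to\F$ has a unique \emph{low-degree extension} to a polynomial on $\F^d$ of degree less than $h$ in each variable. The extension depends linearly on the function.

\begin{fact}[\cite{AGHP92}]\label{fact:bias}
Let $R$ be a power of two, and let $S$ be the multiset of the $R^2$ vectors $(\Tr(\xi y^i))_{0\le i<\nu}\in\F_2^\nu$ with $\xi,y\in\F_R$. Then $\left|\avg_{g\in S}\chi_a(g)\right|\le\nu/R$ for all $a\ne0$.
\end{fact}
This holds because the average is the fraction of $y\in\F_R$ with $\sum_i a_iy^i=0$.

\section{Simulating Programs with Fingerprints}\label{sec:sim}

In this section we define the object that the simulation needs, state the two constructions of it, and derive the theorems.

\subsection{The \textsc{Fingerprint} interface}

\begin{definition}[$(n,\eps)$-\textsc{Fingerprint}]\label{def:fp}
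An $(n,\eps)$-\textsc{Fingerprint} for $w$ registers consists of a dimension $B\le n$ and the following data.
\begin{itemize}
\item For each $x\in\F_2^w$, a nonzero $B\times B$ matrix $\rho(x)\succeq0$ with entries in $\{0,\pm1\}$, and an orthogonal projection $P(x)$ with $P(x)\rho(x)=\rho(x)$.
\item For each register $k$, a signed permutation matrix $U_k$ such that, for all $x$,
\[ U_k\rho(x)U_k^\top=\rho(x+e_k),\qquad U_kP(x)U_k^\top=P(x+e_k).\]
\item For each register $k$ and bit $b$, a system $\textsc{Read}(k,b)$ of size at most $n$, with $O(n^4)$ equations, all homogeneous, and with a distinguished $B\times B$ block $\rho$. It has two properties.
\begin{itemize}
\item \emph{Completeness.} If $x_k=b$, there is an exact solution with $\rho=\rho(x)$ and all entries in $\{0,\pm1\}$.
\item \emph{Soundness.} For every $\tau$-solution and every $x^*$ with $x^*_k\neq b$,
\[ \langle P(x^*),\rho\rangle\le\eps\cdot\tr\rho+9n^3\tau. \]
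\end{itemize}
\end{itemize}
We require that $\rho(x)$, $U_k$ and the readers can be written down in depth $\mathrm{polylog}(n)$ and work $\mathrm{poly}(n)$. The \textsc{Fingerprint} is \emph{linear} if $\rho(x)$, $P(x)$ and $\rho$ are diagonal and the readers are linear systems.
\end{definition}

The projections $P(x)$ appear only in the analysis. We prove the next two lemmas in Sections~\ref{sec:sdp} and~\ref{sec:lp}.

\begin{lemma}[Semidefinite \textsc{Fingerprint}]\label{lem:sdp}
For every constant integer $s\ge3$ there is an $(n,1/T)$-\textsc{Fingerprint} for $w$ registers with $n\le w^{O(s^3)}\,T^{s/(s-2)+o(1)}$.
\end{lemma}

\begin{lemma}[Linear \textsc{Fingerprint}]\label{lem:lp}
Fix $a<2$. For $w\le\log^aT$ there is a linear $(n,1/T)$-\textsc{Fingerprint} with $T^2\le B\le n\le T^{2+o(1)}$. Each of its readers has $T^{2+o(1)}$ nonzero coefficients.
\end{lemma}

\subsection{The simulation}

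Fix a program and an $(n,\eps)$-\textsc{Fingerprint} with $\eps=1/T$. Let $x^t$ be the memory after $t$ instructions. The reduction knows only $x^0$.

Suppose that instruction $t$ is $x_k\leftarrow\neg(x_i\wedge x_j)$. A \emph{branch} of it is an assignment $b$ of bits to the set of registers $\{i,j,k\}$. We let $U_{t,b}=U_k$ if the instruction flips $x_k$ under $b$, and $U_{t,b}=I$ otherwise.

The system has $B\times B$ blocks $\rho_0,\dots,\rho_T$, and a block $\rho_{t,b}$ for each instruction and branch. We impose, entry by entry,
\begin{equation}\label{eq:chain}
\rho_0=\rho(x^0),\qquad
\rho_{t-1}=\sum_b\rho_{t,b},\qquad
\rho_t=\sum_bU_{t,b}\,\rho_{t,b}\,U_{t,b}^\top .
\end{equation}
For each $t$, $b$ and each register $r$ assigned by $b$, we add a fresh copy of $\textsc{Read}(r,b_r)$ whose distinguished block is $\rho_{t,b}$. Finally we add a copy of $\textsc{Read}(1,1)$ whose distinguished block is $\rho_T$. The total size is at most $35Tn$, and we pad it with unused variables to $N=35Tn$. There are $O(Tn^4)\le N^5$ equations.

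\subsection{Making progress with one instruction}

For a $\tau$-solution, write $P_t=P(x^t)$ and define the \emph{wrong mass}
\[ \Delta_t=\langle I-P_t,\rho_t\rangle\ge0 .\]

\begin{lemma}\label{lem:step}
Every $\tau$-solution satisfies $\Delta_t\le(\Delta_{t-1}+65n^3\tau)/(1-\eps)$ for $1\le t\le T$.
\end{lemma}
\begin{proof}
Let $\Delta_{t,b}=\langle I-P_t,\,U_{t,b}\rho_{t,b}U_{t,b}^\top\rangle$. If $b$ agrees with $x^{t-1}$, then $U_{t,b}P_{t-1}U_{t,b}^\top=P_t$, so
\[ \Delta_{t,b}=\langle I-P_{t-1},\rho_{t,b}\rangle\ge 0. \]
Each of the at most seven other branches assigns a wrong value to some register. By soundness of the reader for that register,
\[ \Delta_{t,b}\le\tr\rho_{t,b}\le\frac{\langle I-P_{t-1},\rho_{t,b}\rangle+9n^3\tau}{1-\eps}. \]
The entries of a projection have magnitude at most $1$. So an entrywise error of $\tau$ in~\eqref{eq:chain} changes an inner product with $I-P_t$ or $I-P_{t-1}$ by at most $n^2\tau$. Summing over the branches,
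\[ \Delta_t\le\sum_b\Delta_{t,b}+n^2\tau\le\frac{\Delta_{t-1}+n^2\tau+63n^3\tau}{1-\eps}+n^2\tau. \qedhere\]
\end{proof}

\begin{lemma}[Simulation]\label{lem:sim}
If the program outputs $1$, the system is a yes-instance. Otherwise it is a no-instance.
\end{lemma}
\begin{proof}
Suppose that the output is $1$. Set $\rho_t=\rho(x^t)$, and set $\rho_{t,b}=\rho(x^{t-1})$ on the branch that agrees with $x^{t-1}$. Use completeness for the readers of these blocks and for the final reader. On all other branches set every variable to zero, which is allowed since the readers are homogeneous.

Suppose that the output is $0$, and consider a $\tau$-solution. We have $\Delta_0\le n^2\tau$ and $(1-\eps)^{-T}\le4$. Lemma~\ref{lem:step} therefore gives $\Delta_T\le264Tn^3\tau$. Soundness of the final reader, with $x^*=x^T$, gives
\[ \tr\rho_T\le2(\Delta_T+9n^3\tau)\le546Tn^3\tau. \]
On the other hand $\tr\rho(x^0)\ge1$, so taking traces in~\eqref{eq:chain} gives $\tr\rho_T\ge1-3Tn\tau$. Hence $\tau\ge1/(549Tn^3)>N^{-4}$.
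\end{proof}

\subsection{Proof of Theorems~\ref{thm:sdp} and~\ref{thm:lp}}

\paragraph{Semidefinite programs.}
Choose $s$ with $s/(s-2)\le1+\eta/2$, and apply Lemma~\ref{lem:sim} to the \textsc{Fingerprint} of Lemma~\ref{lem:sdp}. This gives $N=35Tn\le c\,w^cT^{2+\eta}$. The parts of the system that belong to different instructions can be written down independently, so the reduction has polylogarithmic depth.

Now suppose that \textsc{GapSDP} has an algorithm of depth $O(N^{1/2-\delta})$ and polynomial work, where $\delta<1/2$. Take $\eta=\delta$ and $\gamma=\delta/c$. A program with $w\le T^\gamma$ gives $N=O(T^{2+2\delta})$. It is then evaluated in depth $O(T^{(2+2\delta)(1/2-\delta)})=O(T^{1-\delta})$ and polynomial work, contradicting Hypothesis~\ref{hyp:A}.

\paragraph{Linear programs.}
Use the \textsc{Fingerprint} of Lemma~\ref{lem:lp}, and let $\rho_t$ and $\rho_{t,b}$ be diagonal. Conjugation by a signed permutation only permutes the diagonal, so the whole system is linear. It has $N=T^{3+o(1)}$ variables and nonzero coefficients. An algorithm of depth $O(N^{1/3-\delta})$ would evaluate the program in depth $T^{1-3\delta+o(1)}$. With $a$ taken from Hypothesis~\ref{hyp:B}, this is a contradiction. \qed

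\paragraph{Iterations.}
A rational linear system, singular or not, can be solved in polylogarithmic depth and polynomial work~\cite{BGH82,Mul87}. A least squares problem reduces to its normal equations. Thus $r$ iterations have depth $rN^{o(1)}$, and Corollary~\ref{cor:iter} follows. Corollary~\ref{cor:flow} is proved in Appendix~\ref{app:flow}.

\section{An Efficient Semidefinite \textsc{Fingerprint}}\label{sec:sdp}

In this section we prove Lemma~\ref{lem:sdp}. Let $R$ be the least power of two with $R\ge\ell^{2s}$, and set
\[
Q=R^s,\qquad h=\lceil\sqrt\ell\,\rceil,\qquad d=\left\lceil\frac{\log w}{\log h}\right\rceil,\qquad \nu=s(d+1)\log Q,
\]
\[
\beta=\frac{dh}{Q},\qquad \lambda=\frac{\ell^2}{R},\qquad \theta=R^{-(s-2)}.
\]
Here $\beta$ will bound the bias of a base code, $\lambda$ the expansion of a walk, and $\theta$ the contraction in one block of $s$ steps. Let $J$ be the least integer with $\theta^{2J}\le1/T$. The following routine estimates are checked in Appendix~\ref{app:par}.

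\begin{lemma}\label{lem:par}
We have $\nu/R\le\lambda\le1$ and $\lambda^s+s\lambda^{s-1}+s^2\beta\le\theta$. Moreover $Q^{d+h}\le w^{O(s^2)}T^{o(1)}$ and $R^{2sJ}\le T^{s/(s-2)+o(1)}$.
\end{lemma}

\subsection{The base code}

Let $\F=\F_Q$, and fix $H\subseteq\F$ of size $h$. Assign the registers to distinct points of $H^d$, and put the value $0$ on the unused points. Let $p_x:\F^d\to\F$ be the low-degree extension of the state $x$. It is $\F_2$-linear in $x$. The positions of the base code are $\Omega=\F^d\times\F$, and the symbol at $(\alpha,\xi)$ is
\[ z_{(\alpha,\xi)}(x)=(-1)^{\Tr(\xi\,p_x(\alpha))}. \]
For any two states,
\begin{equation}\label{eq:agr}
\avg_{o\in\Omega}z_o(x)z_o(x^*)=\avg_{\alpha\in\F^d}\mathbf 1[p_x(\alpha)=p_{x^*}(\alpha)]=:\agr(x).
\end{equation}

On an axis-parallel line in $\F^d$, the polynomial $p_x$ has degree less than $h$. The $\F_2$-linear forms in $x$ that depend only on $p_x$ restricted to this line therefore make up a subspace of size at most $Q^h$. Let $\cL\subseteq\F_2^w$ be the union of these subspaces over all axis-parallel lines. Then $0\in\cL$ and $|\cL|\le dQ^{d+h}$.

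Now fix a register $k$ and a bit $b$, and let $X=\{x:x_k=b\}$. Let $\cA_r$ be the set of vectors obtained by adding $r$ elements of $\cL$ and then setting coordinate $k$ to zero. Let $\cF_r$ be the space of real functions on $X$ spanned by $\{\chi_a:a\in\cA_r\}$. We use three immediate facts.
\begin{itemize}
\item Characters $\chi_a$ with $a_k=0$ are linearly independent on $X$.
\item $\cF_r\subseteq\cF_{r+1}$ and $\cF_r\cdot\cF_{r'}\subseteq\cF_{r+r'}$.
\item By Fourier expansion, every real function of the restriction of $p_x$ to one axis-parallel line lies in $\cF_1$. In particular $z_o\in\cF_1$ and $\agr\in\cF_1$.
\end{itemize}

The next lemma is the hybrid argument from the sum-check protocol~\cite{LFKN92}, written as a sum of squares.

\begin{lemma}\label{lem:agr}
If $x^*_k\neq b$, then $\beta^2-\agr^2$ is a sum of squares of functions in $\cF_2$.
\end{lemma}
\begin{proof}
Let $\kappa\in H^d$ be the point that holds register $k$, and let $q=p_x+p_{x^*}$. For $\alpha\in\F^d$ and $0\le j\le d$, put
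\[ I_j=\mathbf 1[q(\alpha_1,\dots,\alpha_j,\kappa_{j+1},\dots,\kappa_d)=0]. \]
On $X$ we have $q(\kappa)=1$, so $I_0=0$. Also $\agr=\avg_\alpha I_d$. Telescoping gives
\[ \beta-\agr=\sum_{j=1}^d\ \avg_{\alpha_1,\dots,\alpha_{j-1}}\left[\frac hQ-\avg_{\alpha_j}\,(I_j-I_{j-1})\right]. \]
Each bracket depends only on $q$ restricted to one line in direction $j$. If $q$ vanishes on that line, then $I_j=I_{j-1}=1$. Otherwise it has fewer than $h$ roots there. In both cases the bracket is nonnegative, and its square root lies in $\cF_1$.

Thus $\beta-\agr$ is a sum of squares of functions in $\cF_1$. So is $\beta+\agr$, since $\agr$ is an average of indicator functions in $\cF_1$. The lemma follows by multiplying the two.
\end{proof}

\subsection{Walks}

Let $V=\Omega^s$, viewed as the vector space $\F_2^\nu$, and let $S\subseteq V$ be the multiset of Fact~\ref{fact:bias}. For $\omega=(o_1,\dots,o_s)\in V$, put $\rot(\omega)=(o_2,\dots,o_s,o_1)$ and $z_\omega=z_{o_1}$.

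Let $\cI_j=V\times S^{js}$. An index $I=(\omega^0,g_1,\dots,g_{js})\in\cI_j$ describes the walk $\omega^i=\rot(\omega^{i-1})+g_i$. Define $u_j(x)\in\{\pm1\}^{\cI_j}$ by
\[ u_j(x)[I]=\prod_{i=0}^{js-1}z_{\omega^i}(x). \]
In particular $u_0$ is the all-ones vector. The \textsc{Fingerprint} has $B=|\cI_J|$ and
\[ \rho(x)=u_J(x)u_J(x)^\top,\qquad P(x)=\rho(x)/B,\qquad U_k=\mathrm{diag}(u_J(e_k)). \]
Every entry of $u_J(x)$ is a character of $x$, so $U_k$ has the required property.

For $I\in\cI_j$ with $j\ge1$, let $I^-\in\cI_{j-1}$ be its prefix. The product of the last $s$ factors of $u_j(x)[I]$ equals $\sigma_I\chi_{a_I}(x)$ on $X$, for some sign $\sigma_I$ and some $a_I\in\cA_s$. For $v\in\R^{\cI_{j-1}}$, define its \emph{extension}
\[ (\ext v)[I]=\sigma_I\,\chi_{a_I}(x)\,v[I^-]. \]
Then $u_j(x)=\ext u_{j-1}(x)$ for $x\in X$.

For the analysis, fix $x^*$ with $x^*_k\ne b$. We use three operators on $\R^V$:
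\begin{itemize}
\item the walk operator, $(\WW c)(\omega)=\avg_{g\in S}c(\rot^{-1}(\omega+g))$,
\item the projection $\MM$ onto the constant vectors, and
\item the diagonal matrix $\ZZ=\ZZ(x)$ with entries $z_\omega(x)z_\omega(x^*)$.
\end{itemize}
The operator $\WW$ is a permutation followed by the averaging operator of a Cayley graph. By Fact~\ref{fact:bias}, the remainder $\EE=\WW-\MM$ has spectral norm at most $\lambda$.

For fixed $g_1,\dots,g_{js}$, the map $\omega^0\mapsto\omega^{js}$ is a bijection. So each vertex is the endpoint of the same number of walks. Define $C_j:\R^{\cI_j}\to\R^V$ by
\[ (C_jv)(\omega)=\avg_{I\in\cI_j:\ \omega^{js}=\omega}u_j(x^*)[I]\cdot v[I]. \]
One more step of the walk multiplies by the sign at the current vertex and then moves. Hence
\begin{equation}\label{eq:intertwine}
C_j\ext v=(\WW\ZZ)^s\,C_{j-1}v .
\end{equation}

The purpose of the rotation is the following identity, which says that short walks see independent symbols.

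\begin{lemma}\label{lem:return}
For $0\le i<s$ we have $\MM\ZZ(\WW\ZZ)^i\MM=\agr^{i+1}\cdot\MM$.
\end{lemma}
\begin{proof}
The left side is $\MM$ times the expected product of the diagonal entries of $\ZZ$ at $\omega^0,\dots,\omega^i$, for a uniformly random walk. Fix $g_1,\dots,g_i$. The first components of $\omega^0,\dots,\omega^i$ are then fixed shifts of the first $i+1$ components of $\omega^0$. They are therefore independent and uniform in $\Omega$, and~\eqref{eq:agr} applies to each.
\end{proof}

\subsection{The reader}

Let $\cA=\cA_{s+1}$. The system $\textsc{Read}(k,b)$ has blocks $\rho_0,\dots,\rho_J$ and $Y_1,\dots,Y_J$, and its distinguished block is $\rho_J$. The block $\rho_j$ is indexed by $\cI_j$, and $Y_j$ is indexed by $\cI_{j-1}\times\cA$. We define the \emph{key} of the entry $Y_j[(I,a),(I',a')]$ to be the pair $(\{I,I'\},a+a')$. For $1\le j\le J$ the equations are as follows.
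\begin{enumerate}
\item[(E1)] Any two entries of $Y_j$ with the same key are equal.
\item[(E2)] $\rho_{j-1}[I,I']=Y_j[(I,0),(I',0)]$ for $I,I'\in\cI_{j-1}$.
\item[(E3)] $\rho_j[I,I']=\sigma_I\sigma_{I'}\,Y_j[(I^-,a_I),(I'^-,a_{I'})]$ for $I,I'\in\cI_j$.
\end{enumerate}
For $x\in X$, these are satisfied by $\rho_j=u_j(x)u_j(x)^\top$ and $Y_j=y_jy_j^\top$, where $y_j[I,a]=u_{j-1}(x)[I]\,\chi_a(x)$. This proves completeness.

For soundness we track the linear functional
\[ \varphi_j(\rho)=\frac1{|V|}\langle C_j^\top C_j,\rho\rangle. \]
Its coefficients have absolute sum $1$. Given a matrix $Y$ indexed like $Y_j$, let $Y^{\mathrm{in}}$ and $Y^{\mathrm{out}}$ denote the matrices on the right sides of (E2) and (E3).

\begin{lemma}[Contraction]\label{lem:contract}
If $Y\succeq0$ satisfies \textup{(E1)} exactly, then $\varphi_j(Y^{\mathrm{out}})\le\theta^2\varphi_{j-1}(Y^{\mathrm{in}})$.
\end{lemma}
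\begin{proof}
We view $Y$ as a moment matrix, as in~\cite{Las01}. Let $v=(v_I)_{I\in\cI_{j-1}}$ be formal variables. A \emph{form of degree $r$} is an expression $\sum_Iv_If_I(x)$ with all $f_I\in\cF_r$.

The products $v_Iv_{I'}\chi_{a+a'}$ with distinct keys are linearly independent. By (E1) we can therefore define a linear functional $\pE$ on their span by
\[ \pE[v_Iv_{I'}\chi_{a+a'}]=Y[(I,a),(I',a')]. \]
Since $Y\succeq0$, we have $\pE[F^2]\ge0$ for every form $F$ of degree $s+1$. For a vector $F=(F_\omega)_{\omega\in V}$ of such forms, put
\[ \nY{F}^2=\avg_{\omega}\pE[F_\omega^2]. \]
This is a seminorm, and it has three properties.
\begin{enumerate}
\item[(a)] $\nY{AF}\le\|A\|\cdot\nY{F}$ for every real matrix $A$. Indeed, $\|A\|^2I-A^\top A=D^\top D$ for some real $D$, and $\nY{DF}^2\ge0$.
\item[(b)] If $F$ has degree $s$, then $\nY{\ZZ F}=\nY{F}$, since $(\ZZ F)_\omega^2=F_\omega^2$.
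\item[(c)] If $F$ has degree $s-1$, then $\nY{\agr\cdot F}\le\beta\nY{F}$. Indeed, by Lemma~\ref{lem:agr}, $(\beta^2-\agr^2)F_\omega^2$ is a sum of squares of forms of degree $s+1$.
\end{enumerate}

Let $c=C_{j-1}v$, a vector of forms of degree $0$. By the definitions and~\eqref{eq:intertwine},
\[ \varphi_{j-1}(Y^{\mathrm{in}})=\nY{c}^2,\qquad \varphi_j(Y^{\mathrm{out}})=\nY{(\WW\ZZ)^sc}^2. \]
Substitute $\WW=\MM+\EE$ in each of the $s$ factors, and group the terms by the first and last occurrence of $\MM$. Using Lemma~\ref{lem:return} for the part between them,
\[
(\WW\ZZ)^s=(\EE\ZZ)^s+\sum_{i=0}^{s-1}(\EE\ZZ)^i\,\MM\ZZ\,(\EE\ZZ)^{s-1-i}
+\sum_{\substack{i,i'\ge0\\ i+i'\le s-2}}(\EE\ZZ)^i\,\agr^{\,s-1-i-i'}\,\MM\ZZ\,(\EE\ZZ)^{i'} .
\]
Every term contains exactly $s$ factors equal to $\ZZ$ or $\agr$, and each of them raises the degree by one. So when we apply a term to $c$ from right to left, (b) and (c) are used only on forms of degree at most $s-1$.

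The first term multiplies the seminorm by at most $\lambda^s$. Each term of the first sum multiplies it by at most $\lambda^{s-1}$, and each term of the second sum by at most $\beta$. By the triangle inequality and Lemma~\ref{lem:par},
\[ \nY{(\WW\ZZ)^sc}\le(\lambda^s+s\lambda^{s-1}+s^2\beta)\nY{c}\le\theta\nY{c}.\qedhere \]
\end{proof}

\subsection{Proving Lemma~\ref{lem:sdp}}

\paragraph{Size.}
Let $n=2(J+1)B|\cA|$, which bounds the size of every reader if we take the largest $|\cA|$ over all $k$. We have $B=Q^{s(d+1)}R^{2sJ}$, $|\cA|\le(dQ^{d+h})^{s+1}$ and $J\le\ell$. Lemma~\ref{lem:par} gives $n\le w^{O(s^3)}T^{s/(s-2)+o(1)}$.

The fields have polylogarithmic size and can be found by exhaustive search. Each element of $\cL$ is a $w$-bit vector given by Lagrange interpolation. The set $\cA$, the keys and the pairs $(\sigma_I,a_I)$ are obtained by adding and comparing such vectors. All of this takes depth $\mathrm{polylog}(n)$ and work $\mathrm{poly}(n)$.

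\paragraph{Soundness.}
Consider a $\tau$-solution. We first round each $Y_j$ to an exact solution of (E1). Replace every entry by the average of the entries with its key. This changes each entry by at most $\tau$, so all eigenvalues are now at least $-n\tau$. Then add $n\tau I$. This preserves (E1), because an entry is diagonal exactly when its key has the form $(\{I,I\},0)$.

The resulting matrix $Y$ satisfies the assumptions of Lemma~\ref{lem:contract}. By (E2) and (E3), the matrices $Y^{\mathrm{in}}$ and $Y^{\mathrm{out}}$ are entrywise within $(n+2)\tau$ of $\rho_{j-1}$ and $\rho_j$. Hence
\[ \varphi_j(\rho_j)\le\theta^2\varphi_{j-1}(\rho_{j-1})+2(n+2)\tau. \]

Let $\mu_j$ be the average diagonal entry of $\rho_j$. Applying (E3), (E1) and (E2) in turn gives $|\rho_j[I,I]-\rho_{j-1}[I^-,I^-]|\le3\tau$, so $|\mu_j-\mu_{j-1}|\le3\tau$. Since $C_0$ is the identity, $\varphi_0(\rho_0)=\mu_0$. Therefore
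\[ \varphi_J(\rho_J)\le\theta^{2J}\mu_J+J(2n+7)\tau\le\mu_J/T+9n^2\tau. \]

Finally, for every real vector $v$,
\[ \Big(\avg_Iu_J(x^*)[I]\,v[I]\Big)^2=\Big(\avg_\omega(C_Jv)(\omega)\Big)^2\le\avg_\omega(C_Jv)(\omega)^2 .\]
As $\rho_J\succeq0$, this implies $\langle P(x^*),\rho_J\rangle\le B\,\varphi_J(\rho_J)$. Using $B\mu_J=\tr\rho_J$, we obtain
\[ \langle P(x^*),\rho_J\rangle\le\tr\rho_J/T+9n^3\tau. \tag*{\qed}\]

\section{The Linear \textsc{Fingerprint}}\label{sec:lp}

In this section we prove Lemma~\ref{lem:lp}. We encode the memory by a locally decodable code with few symbols, and hash each symbol with its own seed. A wrong bit makes almost all symbols wrong. The probability that all hash values are right is then close to the inverse of the number of seeds. The reader checks this one decoding line at a time, and forgets each line once its hash values are recorded.

\subsection{The code and its hash}

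Fix a constant $d\ge2$ with $2-1/d>a$. Let $q$ be the largest power of two with $q^d\le\ell/\log^2\ell$, and set
\[ t=q^d,\qquad h=\left\lfloor\frac q{\log\ell}\right\rfloor,\qquad r=d(h-1),\qquad k_0=\left\lfloor\frac{\ell}{q\log^2\ell}\right\rfloor. \]
Then $t=\Theta(\ell/\log^2\ell)$ and $r=o(q)$. Also $h^dk_0=\ell^{2-1/d-o(1)}\ge w$.

Fix $H\subseteq\F_q$ of size $h$, and assign the registers to distinct elements of $H^d\times\{1,\dots,k_0\}$, with zeros elsewhere. Taking low-degree extensions coordinate by coordinate gives a codeword $c_x:\F_q^d\to\F_q^{k_0}$ of total degree at most $r$. It has $t$ symbols, each with at most $\ell$ bits, and it is $\F_2$-linear in $x$.

Let $J=(t-1)/(q-1)$ be the number of lines through a point of $\F_q^d$. Put $e=J(q-1-r)=(1-o(1))t$. Let $Q$ be the least power of two with $(Q/\ell)^e\ge T$, and let $K=\F_Q$. Then
\[ T\le Q^t\le(2\ell)^t\,T^{t/e}=T^{1+o(1)}. \]

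For a symbol with bits $z_0,z_1,\dots$ and a seed $\alpha\in K$, its hash is $\sum_iz_i\alpha^i\in K$. This is $\F_2$-linear in the symbol, and two distinct symbols collide for at most $\ell$ seeds. For a set $G$ of points, seeds $\alpha\in K^G$ and a map $f$ that assigns symbols to these points, we write $\hash_\alpha(f)\in K^G$ for the list of hashes.

The \textsc{Fingerprint} is indexed by pairs $(\alpha,y)\in K^{\F_q^d}\times K^{\F_q^d}$, so $B=Q^{2t}$. Both $\rho(x)$ and $P(x)$ are the diagonal matrix with entries $\mathbf 1[y=\hash_\alpha(c_x)]$. The matrix $U_k$ is the permutation $(\alpha,y)\mapsto(\alpha,y+\hash_\alpha(c_{e_k}))$.

\subsection{The reader}

Fix $k$ and $b$. Let $\kappa\in H^d$ be the point that holds register $k$, and let $L_1,\dots,L_J$ be the lines through $\kappa$. The sets $G_1=L_1$ and $G_j=L_j\setminus\{\kappa\}$, for $j\ge2$, partition $\F_q^d$.

A \emph{view} of $L_j$ is a map $f:L_j\to\F_q^{k_0}$ of degree at most $r$ such that the coordinate of $f(\kappa)$ holding register $k$ equals $b$. The set $\cV_j$ of views has size at most $q^{(r+1)k_0}\le2^{\ell/\log\ell}=T^{o(1)}$.

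The reader has nonnegative variables $\pi_j[\alpha,y]$ for $0\le j\le J$ and $\alpha,y\in K^{G_1\cup\dots\cup G_j}$. Thus $\pi_0$ is a single number, and we let $\pi_J$ be the diagonal of $\rho$. For $1\le j\le J$ there are also nonnegative variables $\psi_j[\alpha,y,f]$, where $(\alpha,y)$ is an index of $\pi_{j-1}$ and $f\in\cV_j$. The equations are
\begin{align}
\pi_{j-1}[\alpha,y]&=\sum_{f\in\cV_j}\psi_j[\alpha,y,f],\label{eq:split}\\
\pi_j[(\alpha,\alpha'),(y,y')]&=\sum_{f\in\cV_j:\ \hash_{\alpha'}(f)=y'}\psi_j[\alpha,y,f]\qquad(\alpha',y'\in K^{G_j}).\label{eq:merge}
\end{align}
The point of this arrangement is that the weight of a view may depend on the earlier seeds $\alpha$, but not on the fresh seeds $\alpha'$.

\subsection{Proof of Lemma~\ref{lem:lp}}

\paragraph{Size.}
Each reader has $O(JB\max_j|\cV_j|)=T^{2+o(1)}$ variables and nonzero coefficients. Let $n$ be the largest size of a reader. We have $\log Q=O(\log^2\ell)$, so the fields and the views can be found by exhaustive search in parallel. This takes depth $\mathrm{polylog}(n)$ and work $\mathrm{poly}(n)$.

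\paragraph{Completeness.}
Let $x_k=b$. Set $\pi_j[\alpha,y]=\mathbf 1[y=\hash_\alpha(c_x)]$, with $\pi_0=1$. Set $\psi_j[\alpha,y,f]$ to $\pi_{j-1}[\alpha,y]$ if $f$ is the restriction of $c_x$ to $L_j$, and to zero otherwise.

\paragraph{Soundness.}
Let $x^*_k\neq b$, and consider a $\tau$-solution. Define
\[ \varphi_j=\avg_\alpha\pi_j[\alpha,\hash_\alpha(c_{x^*})],\qquad \mu_j=\avg_\alpha\sum_y\pi_j[\alpha,y], \]
so that $\varphi_0=\mu_0=\pi_0$.

Every view $f\in\cV_j$ differs from $c_{x^*}$ at $\kappa$. Both have degree at most $r$ on $L_j$, so they differ on at least $q-1-r$ points of $G_j$. Hence $\hash_{\alpha'}(f)=\hash_{\alpha'}(c_{x^*})$ for at most a fraction $\theta=(\ell/Q)^{q-1-r}\le1$ of the seeds $\alpha'\in K^{G_j}$. Averaging~\eqref{eq:merge} over the seeds and then using~\eqref{eq:split} gives
\[ \varphi_j\le\theta\,\varphi_{j-1}+2\tau. \]
Summing the same equations over all hash values gives $|\mu_j-\mu_{j-1}|\le2B\tau$. Since $\theta^J=(\ell/Q)^e\le1/T$, we get
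\[ \varphi_J\le\mu_J/T+4JB\tau. \]
Now multiply by the number of seeds $Q^t\le B$. This yields $\langle P(x^*),\rho\rangle\le\tr\rho/T+4n^3\tau$. \qed

\appendix

\section{Two-Commodity Flow}\label{app:flow}

We prove Corollary~\ref{cor:flow} using Itai's idea of enforcing equal flows by a second commodity~\cite{Ita78}. Ding, Kyng and Zhang~\cite{DKZ22} gave a nearly linear time reduction from general linear programs. Our instances allow a shorter argument, which is evidently parallel.

Let $Ax=b$, $x\ge0$ be the instance from Theorem~\ref{thm:lp}, and let $Z$ be the number of nonzero entries of $A$. By~\eqref{eq:chain} and Lemma~\ref{lem:lp}, $T^3\le Z\le T^{3+o(1)}$. The only inhomogeneous equations set one variable of $\rho_0$ to $1$.

Create a vertex for each row of $A$, and a hub. For each $A_{ij}\ne0$, create a \emph{shared} edge $e_{ij}$ of cost $-1$ between two new vertices. All other edges have cost $0$ and are open to only one commodity.
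\begin{itemize}
\item For the first commodity, add two edges that extend $e_{ij}$ to a path. The path leads from the vertex of row $i$ to the hub if $A_{ij}=1$, and in the opposite direction if $A_{ij}=-1$. Row $i$ supplies $b_i$ units, and the hub absorbs the total.
\item For the second commodity, add edges that link the shared edges of each column $j$ into one directed cycle. This commodity has zero demands.
\end{itemize}
All capacities are $1$, and there are $m=4Z$ edges.

A feasible flow consists of values $f_{ij}\ge0$ for the first commodity on $e_{ij}$, and values $g_j\ge0$ for the second commodity on the cycle of column $j$. The constraints are $\sum_jA_{ij}f_{ij}=b_i$ and $f_{ij}+g_j\le1$. A feasible flow exists: take $g=0$, and send one unit on the single edge of each inhomogeneous row. The cost of a feasible flow is $-Z+\sigma$, where
\[ \sigma=\sum_{A_{ij}\neq0}(1-g_j-f_{ij}) \]
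is a sum of nonnegative terms.

In a yes-instance, a $0/1$ solution $x$ gives $f_{ij}=x_j$ and $g_j=1-x_j$, so the optimal cost is $-Z$. Conversely, given any feasible flow, the vector $x_j=1-g_j\ge0$ violates each equation by at most $\sigma$. So in a no-instance the optimal cost exceeds $-Z+N^{-4}$. Since $N^{-4}\ge3m^{-5}$ for large $T$, an estimate with additive error $m^{-5}$ distinguishes the two cases. As $m=T^{3+o(1)}$, the corollary follows in the same way as Theorem~\ref{thm:lp} and Corollary~\ref{cor:iter}. \qed

\section{Deferred Proofs from Section~\ref{sec:sdp}}\label{app:par}

\begin{proof}[Proof of Lemma~\ref{lem:par}]
Recall that $s$ is a constant, $w\le T$ and $T$ is large. We have $\ell^{2s}\le R<2\ell^{2s}$, so $\lambda\le1$ and $\log Q=O(s^2\log\ell)$. Also $d\le\ell$ and $h\le\ell$. Hence $\nu=O(s^3\ell\log\ell)\le\ell^2$, which gives $\nu/R\le\lambda$.

Next, $\beta\le\ell^2/R^s\le\lambda^s$. Therefore
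\[ \lambda^s+s\lambda^{s-1}+s^2\beta\le(1+s+s^2)\,\frac{\ell^{2s-2}}{R^{s-1}}\le\frac1{R^{s-2}}=\theta, \]
where we used $R\ge\ell^{2s}\ge(1+s+s^2)\ell^{2s-2}$.

Since $\log Q/\log h=O(s^2)$, we have $Q^d\le Q\cdot w^{\log Q/\log h}\le w^{O(s^2)}T^{o(1)}$. Moreover $Q^h=2^{O(s^2\sqrt\ell\log\ell)}=T^{o(1)}$.

Finally, minimality of $J$ gives $R^{2(s-2)(J-1)}<T$. Hence $R^{2sJ}\le R^{2s}\,T^{s/(s-2)}=T^{s/(s-2)+o(1)}$.
\end{proof}

\end{document}
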